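\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\sT}{\mathsf T}
\newcommand{\sB}{\mathsf B}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Poles of the semi-classical zeta function]{Poles of the semi-classical zeta function\\ and the Anosov cocycle}
\author{Claude}
\date{Autonomous unpublished manuscript}
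\keywords{dynamical zeta functions, transfer operator, trace formula, rigidity}

\begin{abstract}
The cohomological theory of dynamical zeta functions predicts that the semi-classical (or Gutzwiller-Voros) zeta function of a negatively curved surface has only finitely many poles in each half-plane $\Re s>-C$. We show that this prediction is false. For pinched contact Anosov flows in dimension three we prove a trace formula for the zeros and poles in the second band, in which the Gutzwiller terms cancel and the periods of the Anosov cocycle remain. It follows that an open and dense set of strictly $1/4$-pinched metrics on a closed surface have infinitely many poles in a vertical strip. Moreover, a strictly $1/4$-pinched surface has constant curvature if and only if this happens for none of its finite covers.
\end{abstract}

\maketitle

\section{Introduction}

The Selberg zeta function of a closed hyperbolic surface is entire, and its non-real zeros lie on a single vertical line. From the dynamical point of view this is the result of a massive cancellation. The function is a quotient of two dynamical determinants, each of which has infinitely many zeros on each of infinitely many vertical lines, and only the first line survives. Guillemin \cite{Gu1} explained the cancellation by the exterior derivative along horocycles, which intertwines the two transfer operators. This is the origin of the cohomological theory of dynamical zeta functions \cite{Ju}.

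In variable curvature the natural substitute for Selberg's function is the semi-classical zeta function $\zeta_{sc}$. Faure and Tsujii \cite{FT1} proved that it is meromorphic and that, in a half-plane reaching past the imaginary axis, it has finitely many poles and its zeros accumulate on that axis. Further to the left the zeros of the determinants form vertical bands, and the question is whether they still cancel. Tsujii \cite{Ts} proposed to read the singularities of $\zeta_{sc}$ as eigenvalues of the flow on leaf-wise cohomology spaces $\mathbb H^k$. In the remark closing his Section~2 he conjectured that, for $k>0$, the flow acts on $\mathbb H^k$ with finite rank up to a strongly contracting remainder. For a surface the poles are attributed to $\mathbb H^1$, so the conjecture predicts finitely many poles in each half-plane $\Re s>-C$. Poles have been observed numerically for open billiards \cite{ER}, but to our knowledge the question has remained open for closed surfaces.

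In this paper we show that the prediction fails, already in the second band, and we identify the obstruction. It is the Anosov cocycle of Hurder and Katok \cite{HK}, the invariant which prevents the horocycle foliations from being $C^2$. Theorem \ref{th:trace} is a trace formula for the zeros minus the poles in the second band. Its main term would vanish if the cancellation were exact, and it turns out to be a sum of periods of this cocycle. Theorem \ref{th:poles} deduces that there are infinitely many poles, and Corollary \ref{cor} characterizes constant curvature. Any cohomological theory which attributes the poles to $\mathbb H^1$ must therefore have infinitely many eigenvalues there in a vertical strip. We use neither the spaces $\mathbb H^k$ nor the theorems of \cite{Ts}.

The main difficulty is that at frequency $\omega$ the effect has relative size $\omega^{-1}$. The invariant foliations are only $C^{2-\epsilon}$, so the linear model describes the dynamics with the larger error $\omega^{-1+\epsilon}$. We get past this in two steps. First we improve the approximate band projector by a bounded number of applications of the dynamics, which keeps it local. Then we arrange that the trace depends on the error only quadratically.

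We build on the Grassmann extension of Cvitanovi\'c and Vattay \cite{CV} and on the description of the bands by Taylor projectors due to Faure and Tsujii \cite{FT1,FT2}. The regularity $C^{2-\epsilon}$ was used to study the first band in \cite{FG,CG}. Testing on pieces of leaves is as in \cite{GL}, and counting resonances through a trace formula is as in \cite{JZ}. Birkhoff invariants are known to appear in the lower order terms of quantum trace formulas \cite{Gu2,Fa}.

Our results have two limitations. The statements on poles need a pinching condition, which isolates the second band. Also, for an individual surface we cannot exclude that the contributions of closed geodesics of equal length always cancel. This is why generic metrics and finite covers appear in Corollary \ref{cor}.

\section{Definitions and the main result}

\subsection{Contact Anosov flows}
Let $\alpha$ be a $C^\infty$ contact form on a closed $3$-manifold $M$, with Reeb field $X$ and flow $f^t$. We assume that $f^t$ is Anosov and that the unstable and stable line bundles $E_u,E_s\subset\ker\alpha$ are orientable. We fix $0<\lambda_-\le\lambda_+$ such that
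\[
C^{-1}e^{\lambda_-t}\le\|Df^t|_{E_u(m)}\|\le Ce^{\lambda_+t}\qquad(m\in M,\ t\ge0).
\]
The flow is \emph{pinched} if $\lambda_+<2\lambda_-$. By \cite[Theorem 3.1]{HK}, $E_u$ and $E_s$ are of class $C^{2-\epsilon}$ for every $\epsilon>0$.

\subsection{Periodic orbits}
We let $\gamma$ run over all periodic orbits, iterates included, and write $\ell_\gamma$ and $\ell^\sharp_\gamma$ for the period and the prime period. In suitable transversal coordinates with $d\alpha=dx\wedge dy$, the Poincar\'e map of $\gamma$ has the Birkhoff normal form
\begin{equation}\label{eq:birk}
\Phi(x,y)=\big(\Lambda_\gamma e^{c_\gamma xy}x,\ \Lambda_\gamma^{-1}e^{-c_\gamma xy}y\big)+O(|(x,y)|^5),\qquad\Lambda_\gamma>1.
\end{equation}
Up to normalization, the Birkhoff invariants $c_\gamma$ are the periods of the Anosov cocycle. They all vanish if and only if the weak stable and unstable foliations are $C^\infty$ (\cite[Theorem 3.4 and Section 5]{HK}; see also \cite{DLVY}). We put
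\[
a(\ell)=\sum_{\gamma:\ \ell_\gamma=\ell}\frac{\ell_\gamma^\sharp\,c_\gamma}{\Lambda_\gamma^{1/2}(\Lambda_\gamma-1)}.
\]

\subsection{Main result}
The semi-classical zeta function is the meromorphic continuation of
\[
\zeta_{sc}(s)=\exp\Big(-\sum_\gamma\frac{\ell_\gamma^\sharp}{\ell_\gamma}\cdot\frac{e^{-s\ell_\gamma}}{\Lambda_\gamma^{1/2}-\Lambda_\gamma^{-1/2}}\Big).
\]
Let $\ord(\rho)$ be its order at $\rho$, which is negative at poles. We fix $\sigma_0\in(-\lambda_-,0)$. In the pinched case we also fix $\sigma_1\in(-2\lambda_-,-\lambda_+)$, and we call
\[
\cS=\{\sigma_1<\Re s\le\sigma_0\}
\]
the \emph{second band}. We write $\hat\varphi(s)=\int\varphi(t)e^{st}dt$.

\begin{Theorem}\label{th:trace}
Let $\varphi\in C_c^\infty(0,\infty)$. There is $\delta>0$ such that, as $\omega\to+\infty$,
\begin{multline}\label{eq:first}
\sum_{\Re\rho>\sigma_0}\ord(\rho)\hat\varphi(\rho-i\omega)\\
=\sum_\gamma\frac{\ell^\sharp_\gamma\,\varphi(\ell_\gamma)e^{-i\omega\ell_\gamma}}{\Lambda_\gamma^{1/2}-\Lambda_\gamma^{-1/2}}\Big(1-\frac{c_\gamma\Lambda_\gamma}{i\omega(\Lambda_\gamma-1)^2}\Big)+O(\omega^{-1-\delta}).
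\end{multline}
If the flow is pinched, we also have
\begin{equation}\label{eq:second}
\sum_{\rho\in\cS}\ord(\rho)\hat\varphi(\rho-i\omega)=\frac1{i\omega}\sum_\ell a(\ell)\varphi(\ell)e^{-i\omega\ell}+O(\omega^{-1-\delta}).
\end{equation}
\end{Theorem}

\begin{Theorem}\label{th:poles}
Suppose that the flow is pinched and that $a(\ell)\ne0$ for some $\ell$. Then, for every $\delta>0$ and all large $T$, the function $\zeta_{sc}$ has at least $T^{1-\delta}$ poles and at least $T^{1-\delta}$ zeros in $\cS\cap\{0<\Im s<T\}$, counted with multiplicity.
\end{Theorem}

\subsection{The case of geodesic flows}
Let $\Sigma$ be a closed oriented surface. A negatively curved metric on $\Sigma$ is strictly $1/4$-pinched if the maximum of the absolute value of its curvature is less than four times the minimum. Its geodesic flow is then a pinched contact Anosov flow.

\begin{Corollary}\label{cor}
\begin{enumerate}
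\item The strictly $1/4$-pinched metrics on $\Sigma$ for which $\zeta_{sc}$ has infinitely many poles in the second band contain a $C^\infty$-open and dense set.
\item A strictly $1/4$-pinched metric has constant curvature if and only if, for every finite cover of $\Sigma$, the function $\zeta_{sc}$ has only finitely many poles in the second band.
\end{enumerate}
\end{Corollary}

\begin{proof}
By Ghys \cite{Gh}, smooth weak foliations force constant curvature. So if the curvature is not constant, some prime orbit $\gamma$ has $c_\gamma\neq0$. The reversed orbit has the same $\Lambda_\gamma$ and $c_\gamma$, as one sees by exchanging $x$ and $y$ in \eqref{eq:birk}.

(1) Metrics of non-constant curvature in which distinct unoriented closed geodesics have distinct lengths are dense \cite{Ab}. For these, $a(\ell_\gamma)\ne0$. The condition $a\not\equiv0$ is open. Indeed, under a small perturbation the finitely many orbits of length $\ell$ persist, and their total contribution stays non-zero even if their lengths separate.

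(2) In constant curvature $\zeta_{sc}$ is a Selberg zeta function, hence entire. Otherwise take $\gamma$ as above. No closed geodesic of length $\ell_\gamma$, other than $\gamma^{\pm1}$, is conjugate in $\pi_1(\Sigma)$ into $\langle\gamma\rangle$. In a surface group, an element which is not conjugate into a finitely generated subgroup stays so in some finite quotient \cite[Theorem C]{RZ}. Choose one quotient that works for all these geodesics, and take the cover given by the action on the cosets of the image of $\langle\gamma\rangle$. Among the closed geodesics of length $\ell_\gamma$, only $\gamma^{\pm1}$ have closed lifts to this cover. Hence $a(\ell_\gamma)\ne0$ for the cover, and Theorem \ref{th:poles} applies.
\end{proof}

\section{The Grassmann extension}

\subsection{Transfer operators}
Choose $C^1$ sections of $E_u$ and $E_s$ which the flow expands and contracts at a pointwise positive rate, and approximate them in $C^1$ by a smooth frame $X_1,X_2$ of $\ker\alpha$. Let $G$ be the projective bundle of $\ker\alpha$, with fibre coordinate $p$ labelling the line through $X_1+pX_2$. If the approximation is good, then $E_u$ lies in $\{|p|<1/10\}$, $E_s$ lies in $\{|p|>10\}$, and $|p|$ strictly decreases along the induced flow while $1/10\le|p|\le10$. The graph of $E_u$ is a hyperbolic attractor. Its periodic orbit over $\gamma$ has multipliers $\Lambda_\gamma$, $\Lambda_\gamma^{-1}$, $\Lambda_\gamma^{-2}$.

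Let $k\in\{0,1,2,3\}$ and $b=\frac12-k$. We consider even functions $\psi(m,v)$ on $\ker\alpha\setminus0$ which are homogeneous of degree $b$ in $v$, and identify them with functions on $G$ by restriction to unit vectors. The transfer operator is $\cL^t\psi(m,v)=\psi(f^tm,Df^tv)$.

We apply \cite[Theorems 1, 2 and 4]{DG} on $\mathcal U=\{|p|<2\}$. They say that $\int_0^\infty e^{-st}\cL^tdt:C_c^\infty(\mathcal U)\to\mathcal D'(\mathcal U)$ continues meromorphically to $\mathbb C$, that its residue at a point $\rho$ has finite rank $m_k(\rho)$, and that
\[
\sum_\gamma\frac{\ell_\gamma^\sharp\,e^{-s\ell_\gamma}\Lambda_\gamma^{1/2-k}}{(\Lambda_\gamma-1)(1-\Lambda_\gamma^{-1})(1-\Lambda_\gamma^{-2})}
\]
continues meromorphically with simple poles of residue $m_k(\rho)$. Summing over $k$ with the signs $+,-,-,+$ gives $\zeta_{sc}'/\zeta_{sc}$. Hence
\begin{equation}\label{eq:ord}
\ord(\rho)=m_0(\rho)-m_1(\rho)-m_2(\rho)+m_3(\rho).
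\end{equation}

\subsection{Anisotropic Sobolev space}
Take $C_0\ge0$ with $\|\cL^t\|_{L^2}\le e^{C_0t}$ for $t\ge0$, and put $A=6C_0+40(\lambda_++1)$.

\begin{Lemma}\label{lm:space}
There are a smooth $V\ge0$ vanishing on $\mathcal U$, a Hilbert space $\cH$ with $H^r(G)\subset\cH\subset H^{-r}(G)$ for some $r$, and a pseudo-differential operator $W$ of order $0$ with kernel supported over $\{|p|<5\}^2$, such that the following holds. Let $P$ be the generator of $\cL^t$ minus $V$. Then $P$ is elliptic on the wavefront set of $W$, and $P-W$ generates a strongly continuous semi-group $\cM^t$ on $\cH$ with $\|\cM^t\|\le Ce^{-At}$.
\end{Lemma}

\begin{proof}
This is the construction of \cite{FS}, adapted to an attractor. Let $H$ generate the lift to $T^*G$ of the reversed flow. Over $\{|p|\le10\}$ the cotangent bundle is the sum of three continuous invariant subbundles: $\mathbb R\alpha$, an expanded one and a contracted one. For any $A'$, the averaging argument of \cite[Lemma 1.2]{FS} gives there a symbol $\mathcal G$ of the form $n(\xi)\log|\xi|$ for large $\xi$, with a suitable norm, such that $|n|\le r$ and $Hn\le0$. It satisfies $H\mathcal G\le-A'$ outside an exceptional set, which is the union of a compact set and a closed cone where $P$ is elliptic.

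Replace $n$ by $\beta(n+r)-r$, where $\beta(p)$ decreases from $1$ to $0$ as $|p|$ goes from $5$ to $10$. Then $Hn\le0$ everywhere, so $H\mathcal G$ is bounded above. Take $V$ large on $\{|p|\ge3\}$. Take a symbol $w\ge0$ which is large on the exceptional set over $\{|p|\le3\}$ and supported near it. Then $H\mathcal G-V-w\le-A'$ everywhere. Quantize with a small fixed semi-classical parameter, and put $\cH=\mathrm{Op}(e^{\mathcal G})^{-1}L^2$ and $W=\mathrm{Op}(w)$. For $A'$ large, the sharp G\aa rding inequality gives $\Re(P-W)\le-A$ on $\cH$.
\end{proof}

From now on $\cL^t=e^{tP}$; nothing is changed on $\mathcal U$. By ellipticity, for each $j$ there are $W_j,W_j'$ of order $-j$ such that
\begin{equation}\label{eq:W}
W=W_jP^j=P^jW_j'\quad\text{modulo smoothing operators.}
\end{equation}
Thus $W(s-P+W)^{-1}$ is compact, and $s-P$ is Fredholm of index zero for $\Re s>-A$.

In this half-plane the algebraic multiplicity of $\rho$ as an eigenvalue of $P$ is $m_k(\rho)$. To see this it suffices to check that no eigenvector $u$ of $P$ vanishes on $\mathcal U$, and likewise for the transpose. If it did, it would vanish on the basin of the attractor, because its support is invariant. Then $Wu=0$, so $(\rho-P+W)u=0$ and $u=0$.

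\section{Localization at high frequency}

\subsection{Conventions}
We let $\omega\to+\infty$ and put
\[
h=\omega^{-1/2},\qquad R=h^{-\epsilon},\qquad t_0=L\log R.
\]
The large constant $L\ge4/\lambda_-$ is fixed in Proposition \ref{pp:gap}, and $\epsilon>0$ is chosen last. In $R^C$ and $Ct_0$ the constant $C$ never depends on $\epsilon$, so $R^C$ is an arbitrarily small power of $1/h$. In $h^{-K}$ the exponent $K$ may depend on $\epsilon$, but not on $\omega$ or on the number of derivatives taken.

A family $u=u_\omega$ in $\cH$ or $L^2(G)$ is \emph{monochromatic} if, for some $\tau<1$, we have $\|(P-i\omega)^ju\|\le C_jh^{-K}\omega^{\tau j}$ for all $j$. Take a Schwartz function $\theta$ supported in $[0,\infty)$, with integral one and vanishing higher moments. Take $\theta_0\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For $0<\tau<1$, the \emph{filter}
\[
\Theta_\tau=\int\omega^\tau\theta(\omega^\tau t)\theta_0(t)e^{-i\omega t}\cL^tdt
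\]
is uniformly bounded and has monochromatic range. By Taylor's formula it fixes a given monochromatic family up to $O(h^\infty)$, once $\tau$ is close to $1$.

For operators on $L^2$ we write $B=\cO(\eta)$ if $\|B\Theta_\tau\|=O(\eta)$ for every $\tau$. The operators below satisfy $\|\ad_P^jB\|\le C_jh^{-K}\omega^{2j/3}$. Hence they preserve monochromatic families, filters may be inserted between them, and $\cO$-bounds multiply. For the same reason $\cO$-bounds may be used as norm bounds in the trace of a product, if one factor is of trace class with monochromatic range. We write $B\equiv B'$ if $B-B'=\cO(h^N)$, where $N$ may be taken as large as we please. Convergent series are truncated accordingly.

\subsection{The mollifier}
For $w\in\mathbb R^4$ put
\[
\Psi_w(m,p)=\big(\exp(hw_1X_1+hw_2X_2+h^2w_3X)\,m,\ p+w_4\big).
\]
We call $w$ the \emph{rescaled coordinates} at $(m,p)$. In them the fields $hX_1$, $hX_2$, $h^2X$, $\partial_p$ form a uniformly smooth frame. Let $\vartheta$ be a Schwartz function on $\mathbb R^4$ with integral one and vanishing higher moments. Let $\vartheta_R$ be $R^4\vartheta(Rw)$, cut off smoothly to $|w|\le1/10$. With $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, define
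\[
\chi\psi=\chi_0(p)\int\vartheta_R(w)\,\psi\circ\Psi_w\,dw,\qquad Z_t=\chi\cL^t\chi,\qquad Z=Z_{t_0}.
\]
The operator $\chi$ is uniformly bounded on $L^2$. Composing it on either side with one of the four fields costs a factor $R$. So does taking the commutator with $P$, because the flow preserves $\alpha$.

An \emph{unstable element} is a compactly supported density on a curve $(m(x),p(x))$, $|x|\le h$, where $m'=X_1+p_1X_2$ and $|p|,|p_1|\le1/4$. We require $p$, $p_1$ and the density to be bounded with all their $h\partial_x$-derivatives.

A \emph{stable element} is a density on a hypersurface $(f^zm(y),p)$, $|y|\le h$, $|z|\le h^2$, $|p|\le2$, where $m'=X_2+p_2X_1$ and $|p_2|\le1/4$. We require the density to be compactly supported in $(y,z)$, and $p_2$ and the density to be bounded with all their derivatives in $h\partial_y$, $h^2\partial_z$, $\partial_p$.

A stable or unstable \emph{family} is a superposition of such elements, with uniform bounds, against a measure of mass at most $h^{-K}$.

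\begin{Lemma}\label{lm:leaf}
\begin{enumerate}
\item If $\psi$ is a smooth function which is a stable family on $\mathcal U$, and $\phi$ is an unstable family, then $\langle(1-\chi^2)\psi,\phi\rangle=O(h^\infty)$.
\item Let $1\le\varrho\le e^{\lambda_-t/2}$ and $t_0/2\le t\le K\log(1/h)$. Suppose that $\psi$ is $O(h^{-K})$, that each derivative $hX_1$, $hX_2$, $\partial_p$ of it costs a factor $\varrho$, and that each derivative $h^2P$ costs a factor $1$. Then $\cL^t\psi$ is a stable family on $\mathcal U$. If $\phi$ is supported in $\{|p|<5\}$ and satisfies the same bounds, except possibly those for $h^2P$, then the transpose of $\cL^t$ maps $\phi$ to an unstable family.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) It suffices to treat one element of each kind. The cutoffs $\chi_0$ equal $1$ at the relevant points, so
\[
\langle\chi^2\psi,\phi\rangle=\iint\vartheta_R(w)\vartheta_R(w')\,\mathcal I(w,w')\,dw\,dw',\qquad\mathcal I=\langle\psi\circ\Psi_{w'}\circ\Psi_w,\phi\rangle.
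\]
Use rescaled coordinates at a point of the curve. Since both curves $m$ are tangent to $\ker\alpha$, the two elements are uniformly smooth in these coordinates. So are the maps $\Psi_w$, and the displaced curve is uniformly transversal to the hypersurface. Now $\mathcal I$ is the product of the two densities at the intersection point, divided by a Jacobian. Hence all derivatives of $\mathcal I$ are $O(h^{-K})$. The moments of $\vartheta_R$ are $O(R^{-\infty})$, so Taylor's formula gives $\mathcal I(0,0)+O(h^\infty)$.

(2) The conditional densities of the contact volume along the centre-stable and the unstable leaves are uniformly smooth along the leaves \cite{LMM}. Disintegrate $\cL^t\psi$ along the centre-stable leaves times the fibre. In the variables $(y,p)$, all derivatives of the time-$t$ map are $O(e^{-\lambda_-t/2})$, and the weight has bounded distortion. This compensates the factor $\varrho$, while $P$ commutes with $\cL^t$. Disintegrate $\phi$ along the unstable leaves at constant $p$. Their images are uniformly smooth graphs in $\{|p|\le1/4\}$, and the inverse map contracts them in the same way. In both cases cut into small pieces. The total mass is at most $h^{-K}e^{Ct}$.
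\end{proof}

Applying the lemma with $\varrho=R$, we get
\begin{equation}\label{eq:semi}
Z_tZ_{t'}\equiv Z_{t+t'}\qquad(t_0/2\le t,t'\le K\log(1/h)).
\end{equation}

\begin{Lemma}\label{lm:long}
Let $\Theta$ be a filter and $t_1=N_1\log(1/h)$ with $N_1$ large. Let $B$ be $\cL^{t_1}:\cH\to\cH$ or $\chi\cL^{t_0}:\cH\to L^2$. Then, with $K$ independent of $N_1$,
\[
\|B\,\Theta^2(1-\chi^2)\cL^{t_1}\Theta^2\|\le h^{-K}e^{-At_1/4}.
\]
\end{Lemma}

\begin{proof}
By \eqref{eq:W}, both $\Theta W$ and $W\Theta$ map $H^{-r}$ to $H^{j-r}$ with norm $O(\omega^j)$, for every $j$. For $0\le t'\le t$, Duhamel's formula gives
\[
\cL^t=\cL^{t'}\cM^{t-t'}+\int_{t'}^t\cL^uW\cM^{t-u}du=\cM^{t-t'}\cL^{t'}+\int_{t'}^t\cM^{t-u}W\cL^udu.
\]
Take $t'=0$. The first formula bounds $\Theta\cL^t:\cH\to H^{-r}$ by $h^{-K}e^{C_0t}$. The second then gives the same bound for $\Theta^2\cL^t$ on $\cH$.

Now take $t=t_1$ and $t'=t_1/2$. Expand the right-hand factor $\cL^{t_1}$ by the first formula and, if $B=\cL^{t_1}$, expand $B$ by the second. The terms containing $\cM^{t_1/2}$ are at most $h^{-K}e^{(3C_0-A)t_1/2}$. The remaining term is an integral of operators containing $W\Theta^2\cL^u(1-\chi^2)\cL^{u'}\Theta^2W$ with $u,u'\ge t_1/2$, or the same with $\chi\Theta^2\cL^{t_0}$ on the left. These are $O(h^\infty)$ by Lemma \ref{lm:leaf}, with $\varrho=\omega$ next to $W$ and $\varrho=R$ next to $\chi$.
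\end{proof}

\section{The linear model}

\subsection{Adapted flow boxes}
A \emph{flow box} is an immersion $\kappa(x,y,z)=f^z\kappa(x,y,0)$ with $\kappa^*\alpha=dz+x\,dy$. Any transversal coordinates with $d\alpha=dx\wedge dy$ give one, after the transversal is moved along the flow. In a box, $\ker\alpha$ is spanned by
\[
U=\partial_x,\qquad S=\partial_y-x\partial_z.
\]
The bundles $E_u$ and $E_s$ are spanned by $U+q_uS$ and $S+q_sU$, with $q_u,q_s$ independent of $z$. The box is \emph{adapted} if $q_u,q_s$ and their first derivatives vanish at the origin, and $U$ is positively oriented in $E_u$ there.

Every point is the centre of an adapted box with uniform bounds. Indeed, a linear change makes $q_u(0)=q_s(0)=0$. The time-one map of a cubic Hamiltonian $H$ then changes $q_u$ and $q_s$, to first order, by $\pm H_{xx}$ and $\pm H_{yy}$, which are two arbitrary linear forms.

We say \emph{near the axis} for $|x|,|y|\le hR^C$, $|z|\le Ct_0$. There the $C^{2-\epsilon}$ regularity gives
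\begin{equation}\label{eq:slope}
q_u,\ q_s=O(h^2R^C).
\end{equation}
We write a function of degree $b$ in $v=v_1U+v_2S$ as $|v_1|^b\psi(x,y,z,q)$ with $q=v_2/v_1$. Then $\cL^t=e^{t\partial_z}$ on $\mathcal U$, and in a box we use this formula for all real $t$. Near the axis, passing between $p$ and $q$ on $\mathcal U$ costs powers of $R$.

A \emph{symmetry} is a composition of the maps $(x,y,z)\mapsto(x+x_0,y+y_0,z+z_0-x_0y)$ and $D_\Lambda(x,y,z)=(\Lambda x,\Lambda^{-1}y,z)$ with $\Lambda>0$.

\begin{Lemma}\label{lm:trans}
Near the axes, the transition map between two adapted boxes is a symmetry composed with a map that is $O(h^2R^C)$-close to the identity in the coordinates $(x/h,y/h,z/h^2)$. This holds in $C^j$ for each fixed $j$.
\end{Lemma}

\begin{proof}
The map has the form $(\Gamma(x,y),z+\mathsf s(x,y))$, where $\det D\Gamma=1$, $\|\Gamma\|_{C^j}\le R^C$ and $d\mathsf s=x\,dy-\Gamma_1d\Gamma_2$. It preserves $E_u$ and $E_s$. So \eqref{eq:slope} gives $\partial_x\Gamma_2,\ \partial_y\Gamma_1=O(h^2R^C)$. By Taylor's formula the first derivatives of these two functions are $O(hR^C)$. Differentiating $\det D\Gamma=1$ gives the same bound for $\partial_x^2\Gamma_1$ and $\partial_y^2\Gamma_2$. After rescaling, $\Gamma$ is therefore $O(h^2R^C)$-close to an affine map with linear part $\mathrm{diag}(\Lambda,\Lambda^{-1})$. The formula for $d\mathsf s$ gives the claim for the last component.
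\end{proof}

\subsection{The model operators}
Take the Fourier transform in $z$, so that $\partial_z=i\varpi$, and let $\varpi>0$. Write $\psi=\int e^{i\varpi\nu y}\tilde\psi\,d\nu$, and use $\nu$ and $\xi=\sqrt\varpi(x-\nu)$ as variables. Then $U=\sqrt\varpi\,\partial_\xi$ and $S=-i\sqrt\varpi\,\xi$. The translations act unitarily in $\nu$ alone, and
\begin{equation}\label{eq:dil}
D_\Lambda^*\tilde\psi(\nu,\xi,q)=\Lambda^{b+1}\tilde\psi(\Lambda\nu,\Lambda\xi,\Lambda^{-2}q).
\end{equation}
For $j=0,1$ define
\[
\sT_j\tilde\psi=(-1)^j\delta^{(j)}(\xi)\int\xi'^{\,j}\,\tilde\psi(\nu,\xi',0)\,d\xi',
\]
and put $J=\varpi^{-1/2}\sT_0S$ and $J'=-i\varpi^{-1/2}U\sT_0$. We let $J$ lower $b$ by one and $J'$ raise it. The operator $J$ is the model of the leaf-wise exterior derivative; it differentiates along stable leaves because $\cL^t$ is a pull-back.

The $\sT_j$ are idempotents with $\sT_0\sT_1=\sT_1\sT_0=0$, and $JJ'=\sT_0$, $J'J=\sT_1$. All four operators commute with the symmetries. In the original variables $\sT_j$ evaluates at $q=0$ and then applies the kernel
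\begin{equation}\label{eq:ker}
K_0=\frac\varpi{2\pi}e^{i\varpi x(y-y')},\qquad K_1=\big(1+i\varpi(x-x')(y-y')\big)K_0.
\end{equation}
A \emph{model operator} $\sB$ is a linear combination of these four, multiplied by $\theta_0(\varpi/\omega-1)$. This factor is invisible on monochromatic families.

An operator is \emph{local over $f^t$} if its kernel is supported where the input point is within $hR^C$ of the image under $f^t$ of the output point. For $|t|\le Ct_0$ such an operator lifts to every box near the axis. Integrating by parts in \eqref{eq:ker} with $U$ and $S$ shows that $\chi\sB\cL^t\chi$ is local over $f^t$ up to $O(h^\infty)$. We cut off its kernel accordingly.

Near the axis of a box we have
\begin{equation}\label{eq:box}
(\chi\sB\cL^t\chi)(\chi\sB'\cL^{t'}\chi)\equiv\chi\sB\sB'\cL^{t+t'}\chi.
\end{equation}
Here $\sB=1$ is allowed if $t\ge t_0/2$, and $\sB'=1$ is allowed if $t'\ge t_0/2$. To prove this, apply both sides to a monochromatic $u$ and test against $\phi$. By \eqref{eq:ker}, $\sB'\cL^{t'}\chi u$ is independent of $q$, polynomial along the orbits of $S$, and negligible for $|x|\ge hR^C$. The transpose of $\chi\sB\cL^t$ maps $\phi$ to a distribution supported on $q=0$, polynomial along the orbits of $U$, and negligible for $|y|\ge hR^C$. So only points near the axis contribute. There, by \eqref{eq:slope}, these two are a stable and an unstable family, and Lemma \ref{lm:leaf} removes $\chi^2$.

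\subsection{Gluing}
\begin{Proposition}\label{pp:glue}
For each model operator $\sB$ and $|t|\le Ct_0$ there is an operator $[\sB]_t$, local over $f^t$, whose lift to any adapted box differs from $\chi\sB\cL^t\chi$ by $O(h^2R^C)$ in norm near the axis. If we put $[1]_t=Z_t$ for $t\ge t_0/2$, then
\begin{equation}\label{eq:prod}
[\sB]_t[\sB']_{t'}=[\sB\sB']_{t+t'}+\cO(h^2R^C).
\end{equation}
\end{Proposition}

\begin{proof}
Fix $\varpi$ comparable to $\omega$, and consider functions supported in $|x|/h,\ |y|/h,\ |q|\le R^C$. For these, $\langle\sB\psi,\phi\rangle$ is bounded by $R^C$ times Sobolev norms of $\psi$ and $\phi$ of a fixed order in $(x/h,y/h,q)$. The mollifier supplies these derivatives at a cost $R^C$. Since $\sB$ commutes with the symmetries, Lemma \ref{lm:trans} shows that the operators $\chi\sB\cL^t\chi$ defined in two adapted boxes differ by $O(h^2R^C)$.

Take a partition of unity $\beta_l$ at scale $h$ on $M$, and put $[\sB]_t=\sum_l\chi\sB\cL^t\chi\,\beta_l$. The $l$-th term is defined in a box centred on the support of $\beta_l$. This has the first property.

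A local operator is bounded by a constant times the supremum of its norms on balls of radius $hR^{C'}$, if $C'$ is large, because the images of these balls have bounded overlap. Hence \eqref{eq:prod} follows from \eqref{eq:box}.
\end{proof}

Now fix $k$ and $i\in\{0,1\}$; if $i=1$ we assume that the flow is pinched. Put
\[
\sigma=\sigma_i,\qquad\sT=\sum_{0\le j\le i-k}\sT_j,\qquad Q=[\sT]_0,\qquad Y=[\sT]_{-t_0}.
\]
These operators are zero if $k>i$.

\begin{Proposition}\label{pp:gap}
If $L$ is large, then $Z(1-Q)=\cO(R^{-1}e^{\sigma t_0})$ and $Y=\cO(R^{-1}e^{-\sigma t_0})$.
\end{Proposition}

\begin{proof}
It suffices to prove the bounds on a ball of radius $hR^{C'}$. Use adapted boxes centred at the input and at the output. By Lemma \ref{lm:trans} and \eqref{eq:box}, the two operators are $\chi D_\Lambda^*(1-\sT)\chi$ and $\chi(D_\Lambda^*)^{-1}\sT\chi$ up to $\cO(h^2R^C)$. Here $C^{-1}e^{\lambda_-t_0}\le\Lambda\le Ce^{\lambda_+t_0}$.

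By \eqref{eq:dil}, $D_\Lambda^*\sT_j$ is $\Lambda^{-(j+k)}\sT_j$ times a unitary dilation in $\nu$. In the $\xi$ and $q$ variables, $\langle D_\Lambda^*\psi,\phi\rangle$ is a constant times
\[
\int\tilde\psi(\xi,\Lambda^{-2}q)\,\tilde\phi(\xi/\Lambda,q)\,d\xi\,dq.
\]
The terms of order $0$ and $1$ in $\Lambda^{-1}$ are those given by $\sT_0$ and $\sT_1$. So $D_\Lambda^*(1-\sT)$ is $O(\Lambda^{-(i+1)})$ and $(D_\Lambda^*)^{-1}\sT$ is $O(\Lambda^i)$, when both $\psi$ and $\phi$ are measured with a fixed number of derivatives $hU$, $hS$, $\partial_q$ in $L^2$. The boxes are now used only at bounded height. Therefore $\chi$ supplies these derivatives at a cost $R^{C_1}$ with $C_1$ independent of $L$. Since $-(i+1)\lambda_-<\sigma<-i\lambda_+$, the claim follows for large $L$.
\end{proof}

\section{The bands}

\subsection{Splitting of the operator $Z$}
Let $\mu$ range over the annulus $R^{-1/2}\le|\mu|e^{-\sigma t_0}\le R^{1/2}$. By Proposition \ref{pp:gap}, the series
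\[
\cR_0(\mu)=(1-Q)\sum_{j\ge0}\mu^{-j-1}\big(Z(1-Q)\big)^j-\sum_{j\ge1}\mu^{j-1}Y^j
\]
converge geometrically. By \eqref{eq:prod}, $\cR_0(\mu)$ is a left and right inverse of $\mu-Z$ up to $\cO(h^2R^C)$. One more Neumann series gives a Laurent polynomial $\cR(\mu)=\cR_0(\mu)+\cO(h^2R^C)$ with
\[
\cR(\mu)(\mu-Z)\equiv(\mu-Z)\cR(\mu)\equiv1,\qquad\cR(\mu)=\cO(R^C).
\]
Let $-Y^\sharp$ be its constant term, and put $\Pi=ZY^\sharp$. Note that $Y^\sharp=0$ if $k>i$.

The Riesz calculus uses only the resolvent identity and Cauchy's formula, so it applies modulo $\equiv$. It shows that $Y^\sharp$ commutes with whatever commutes with $Z$, in particular with each $Z_t$, and that $Y^\sharp ZY^\sharp\equiv Y^\sharp$. It also shows that the coefficients of $\mu^{-j-1}$ and $\mu^{j-1}$ in $\cR(\mu)$ are $Z^j(1-\Pi)$ and $-(Y^\sharp)^j$. Hence, with $C$ independent of $j$,
\begin{equation}\label{eq:sharp}
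\begin{gathered}
Y^\sharp=Y+\cO(h^2R^C),\\
Z^j(1-\Pi)=\cO(R^{C-j/2}e^{j\sigma t_0}),\qquad(Y^\sharp)^j=\cO(R^{C-j/2}e^{-j\sigma t_0}).
\end{gathered}
\end{equation}

\subsection{Relation to the resonances}
\begin{Lemma}\label{lm:res}
If $|\Re s-\sigma|\le1/(2L)$ and $|\Im s|$ is large, then $s-P$ is invertible on $\cH$ and $\|(s-P)^{-1}\|\le|s|^K$.
\end{Lemma}

\begin{proof}
Suppose not. By complex conjugation and the Fredholm property, there is a sequence with $\omega=\Im s\to+\infty$, $\|u\|=1$ and $(s-P)u=O(h^\infty)$. Averaging $e^{-st}\cL^tu$ against a fixed test function, we may assume that $u$ is monochromatic. We have $\cL^tu=e^{st}u+O(h^\infty)$ for $t=O(\log(1/h))$.

Lemma \ref{lm:long}, with $N_1$ arbitrarily large, gives $\chi\cL^{t_0}(1-\chi^2)u=O(h^\infty)$. This says that $(e^{st_0}-Z)\chi u=O(h^\infty)$. Since $e^{st_0}$ lies in the annulus, $\chi u=O(h^\infty)$. The other case of Lemma \ref{lm:long} now gives $\|e^{2st_1}u\|\le h^{-K}e^{-At_1/4}+O(h^\infty)$. This is false for large $N_1$.
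\end{proof}

Let $\varphi=\varphi_\omega$ be supported in a fixed compact interval, with $|\varphi^{(j)}|\le C_j\omega^{2(j+1)/3}$. Put
\[
g(s)=\hat\varphi(s-i\omega),\qquad\cL^t_g=\int\varphi(t')e^{-i\omega t'}\cL^{t+t'}dt',\qquad Z_g=\chi\cL_g^{t_0}\chi.
\]
The operator $Z_g$ has monochromatic range.

\begin{Proposition}\label{pp:spec}
We have $\sum_{\Re\rho>\sigma}m_k(\rho)|g(\rho)|\le h^{-K}$, and
\[
\sum_{\Re\rho>\sigma}m_k(\rho)g(\rho)=\Tr(Y^\sharp Z_g)+O(h^N).
\]
\end{Proposition}

\begin{proof}
By Lemma \ref{lm:res} there are finitely many eigenvalues with $|\Re\rho-\sigma|\le1/(2L)$. Their contribution is $O(h^\infty)$, and we ignore it. Choose $0<\eta<1/(2L)$ such that none lies on $\Re s=\sigma\pm\eta$. With $C'$ large, put
\[
\cP_t=\frac1{2\pi i}\Big(\int_{\Re s=C'}-\int_{\Re s=\sigma+\eta}\Big)e^{st}g(s)(s-P)^{-1}ds\qquad(t\in\mathbb R).
\]
Write $(s-P)^{-1}=(s-P+W)^{-1}\big(1+W(s-P)^{-1}\big)$. By \eqref{eq:W}, $W(s-P)^{-1}$ is a trace class operator times $(s-P)^{-1}$, with polynomial dependence on $s$, plus a polynomial in $s$. The holomorphic terms do not contribute to the integral. Hence $\cP_t$ is of trace class. It has monochromatic range, and $\cL^{t'}\cP_t=\cP_{t+t'}$ for $t'\ge0$. Moreover
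\begin{equation}\label{eq:Pt}
\begin{gathered}
\|\cP_{-t}\|_{\mathrm{tr}}\le h^{-K}e^{-(\sigma+\eta)t}\qquad(t\ge0),\\
\|\cL_g^t-\cP_t\|\le h^{-K}e^{(\sigma-\eta)t}\qquad(t_0\le t=O(\log(1/h))).
\end{gathered}
\end{equation}
For the second bound we have moved the left line to $\sigma-\eta$.

The generalized eigenspaces of $\cP_0$ for non-zero eigenvalues are finite dimensional and invariant under the resolvent of $P$. So they are spanned by generalized eigenvectors of $P$. On these, $\cP_0$ acts as $g(P)$ or as $0$, according to the side of the line on which $\rho$ lies. Weyl's inequality gives the first claim, and Lidskii's theorem shows that the sum in the second claim is $\Tr\cP_0$.

By Lemma \ref{lm:long} and \eqref{eq:Pt}, with $N_1$ arbitrarily large,
\[
\Tr\cP_0-\Tr\chi\cP_0\chi=\Tr\big(\cL^{t_1}(1-\chi^2)\cL^{t_1}\cP_{-2t_1}\big)=O(h^\infty).
\]
In the same way $Z\chi\cP_t\chi\equiv\chi\cP_{t+t_0}\chi$ for $|t|=O(\log(1/h))$. Define
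\[
v_j=\chi(\cL_g^{jt_0}-\cP_{jt_0})\chi\quad(j\ge1),\qquad v_j=-\chi\cP_{jt_0}\chi\quad(j\le0).
\]
Then $v_{j+1}\equiv Zv_j$ for $j\ne0$ and $v_1\equiv Zv_0+Z_g$, by \eqref{eq:semi}. By \eqref{eq:Pt}, $\|v_j\|\le h^{-K}e^{j\sigma t_0}R^{-\eta L|j|}$. So on the circle $|\mu|=e^{\sigma t_0}$, the truncated series $v(\mu)=\sum\mu^{-j}v_j$ satisfies $(\mu-Z)v(\mu)\equiv Z_g$. Hence $v(\mu)\equiv\cR(\mu)Z_g$, and the constant terms give $\chi\cP_0\chi\equiv Y^\sharp Z_g$.

Both sides have monochromatic range and end with $\chi$. Up to $O(h^\infty)$ in trace norm, $\chi$ has rank $O(h^{-12})$, because each derivative of its kernel costs less than $h^{-3}$ by a power of $h$. Therefore the two traces agree up to an arbitrarily high power of $h$.
\end{proof}

Taking for $\varphi$ a narrow bump, we see in particular that the number of zeros and poles with $\Re\rho>\sigma$ and $|\Im\rho|\le T$ grows at most polynomially in $T$.

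\section{Proofs of the theorems}

\subsection{Reduction to the periodic orbits}
Let $\varphi\in C_c^\infty(0,\infty)$ be fixed. For a bounded, compactly supported function $\varphi_1$, each row of the kernel of $\chi\int\varphi_1(t)\cL^tdt$ is $O(h^{-2}R^C)$ on a set of volume $O(h^2)$ and vanishes elsewhere. The same holds for the columns when $\chi$ is on the right. Since $\varphi$ is a sum of two convolutions of such functions, Hilbert-Schmidt estimates give
\begin{equation}\label{eq:trnorm}
\|Z_g\|_{\mathrm{tr}}\le h^{-2}R^C.
\end{equation}
The same argument bounds by $R^C$ the trace norm of the part of $Z_g$ near the axis of a box.

We first replace $Y^\sharp$ by a local operator. For an integer $n$ put
\[
Y_n=Z^nY^{2n+1}Z^n,\qquad Y'=2Y_n-Y_nZY_n.
\]
Both are local over $f^{-t_0}$. Let $D=Y-Y^\sharp$, and let $D_n$ be the part of $Y_n-Y^\sharp$ that is linear in $D$. Then
\[
(1-\Pi)D_n\equiv Z^n(1-\Pi)D(Y^\sharp)^n,\qquad D_n(1-\Pi)\equiv(Y^\sharp)^nDZ^n(1-\Pi).
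\]
The linear part of $Y'-Y^\sharp$ is the sum of these two terms. By \eqref{eq:sharp}, if $\epsilon$ is small in terms of $n$, then
\begin{equation}\label{eq:Yprime}
Y'=Y^\sharp+\cO(h^2R^{C-n})\qquad\text{with $C$ independent of $n$.}
\end{equation}

Next we use a variant of McWeeny's purification \cite{Mc}. Put $\mathsf p(B)=3BZB-2BZBZB$. Suppose that $Y_*$ commutes with $Z$ and $Y_*ZY_*\equiv Y_*$, and put $\Pi_*=ZY_*$. The linear part of $\mathsf p(Y_*+D)$ is then $[\Pi_*,[\Pi_*,D]]$. So for any $B$,
\begin{equation}\label{eq:pur}
\Tr\big(\mathsf p(Y_*+D)B\big)=\Tr(Y_*B)+\Tr\big([\Pi_*,D]\,[B,\Pi_*]\big)+\cdots,
\end{equation}
where the omitted terms are at least quadratic in $D$.

Apply this with $Y_*=Y^\sharp$ and $B=Z_g$, which commutes with $\Pi$. By \eqref{eq:trnorm} and \eqref{eq:Yprime} the quadratic terms are $O(h^2R^{C-2n})$. We now fix $n$ so large that
\begin{equation}\label{eq:red}
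\Tr(Y^\sharp Z_g)=\Tr\big(\mathsf p(Y')Z_g\big)+O(h^2R^{-1}).
\end{equation}

The operator on the right is an average, over $t\in\operatorname{supp}\varphi$, of operators local over $f^t$. Its trace therefore comes from the $hR^C$-neighbourhoods of finitely many periodic orbits. Near a prime orbit we use the box given by the coordinates \eqref{eq:birk}. This box is adapted: invariance of $E_u$ gives $q_u\circ\Phi=\Lambda^{-2}q_u+O(|(x,y)|^2)$, which forces $dq_u(0)=0$, and similarly for $q_s$.

The box covers a tubular neighbourhood of the orbit. Each iterate $\gamma$ corresponds to a deck transformation
\[
F(x,y,z)=\big(\Phi(x,y),\,z-\ell_\gamma+\mathsf s(x,y)\big),\qquad\mathsf s=\tfrac12c_\gamma(xy)^2+O(|(x,y)|^6),
\]
where $\mathsf s$ is determined by $F^*\alpha=\alpha$. Let $\cF$ be the pull-back by $F$. Let $\beta$ be a function whose translates under the deck group sum to one. We can take $\beta=\beta_0(z)(1+O(|(x,y)|^4))$, where $\beta_0$ is compactly supported and $\int\beta_0=\ell_\gamma^\sharp$. The contribution of $\gamma$ to \eqref{eq:red} is
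\[
\Tr\big(\mathsf p(Y')Z_g\cF\beta\big),
\]
where the operators are lifted to the box and the trace is the integral of the kernel over the diagonal. The integrand is supported near the axis, so this trace is cyclic by Fubini's theorem.

Now apply \eqref{eq:pur} in the box, with $Y_*=\chi\sT\cL^{-t_0}\chi$ and $B=Z_g\cF\beta$. By \eqref{eq:box}, $Y_*$ satisfies the hypotheses, and $\Pi_*\equiv\chi\sT\chi$ commutes with $Z_g$. By Proposition \ref{pp:glue}, $D=Y'-Y_*=\cO(h^2R^C)$. Also $[\cF\beta,\Pi_*]=\cO(h^2R^C)$. For $\cF$ this holds because $F$ is a transition map between adapted boxes and commutes with $\chi$. For $\beta$ it holds because, near the axis, the kernel of $\Pi_*$ is concentrated in $|z-z'|\le h^2R^C$. The relevant part of $Z_g$ has trace norm at most $R^C$. Hence the contribution of $\gamma$ is
\[
\Tr(Y_*Z_g\cF\beta)+O(h^4R^C)=\Tr\big(\sT\,g(\partial_z)\,\cF\,\chi\beta\chi\big)+O(h^4R^C),
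\]
where we have cut off $\beta$ to $|x|,|y|\le hR^C$.

The last trace is the average against $\vartheta_R(w)\vartheta_R(w')$ of the diagonal integrals of $\sT g(\partial_z)\cF\Psi_w^*\beta\Psi_{w'}^*$. By \eqref{eq:ker} these are oscillatory integrals in $(x/h,y/h)$. Their phase is $\varpi h^2(1-\Lambda_\gamma)(x/h)(y/h)$, plus an affine function depending boundedly and smoothly on $(w,w',z)$, plus small terms. By stationary phase their derivatives in $(w,w')$ are bounded. So, as in Lemma \ref{lm:leaf}, we may put $w=w'=0$.

We conclude that the term $\sT_j$ of $\sT$ contributes
\begin{equation}\label{eq:contr}
\frac{\ell_\gamma^\sharp}{2\pi}\int g(i\varpi)e^{-i\varpi\ell_\gamma}\,\tau_j(b,\varpi)\,d\varpi+O(h^4R^C),
\end{equation}
where $\tau_j$ is the stationary phase expansion at the origin of
\[
\iint e^{i\varpi\mathsf s}\,(\partial_x\Phi_1)^b\,K_j\big(\Phi(x,y);x,y\big)\,dx\,dy.
\]

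\subsection{Proof of Theorem \ref{th:trace}}
We drop the index $\gamma$ and put $I=xy$ and $\varkappa=\Lambda-1$. The remainder in \eqref{eq:birk} affects $\tau_j$ only by $O(\varpi^{-2})$. To the order needed, the phase is $-\varkappa I+c(\frac12-\Lambda)I^2$, and $(\partial_x\Phi_1)^b=\Lambda^b(1+2bcI)$. The extra factor in $K_1$ is
\[
1-i\varpi I\big(\varkappa^2\Lambda^{-1}+c(\Lambda-\Lambda^{-1})I\big).
\]
We expand to first order in $c$ and use
\[
\frac\varpi{2\pi}\iint e^{-i\varpi\varkappa I}I^l\,dx\,dy=\frac{l!}{(i\varpi)^l\varkappa^{l+1}}.
\]
Up to $O(\varpi^{-2})$ this gives
\begin{align*}
\tau_0(b,\varpi)&=\frac{\Lambda^b}\varkappa\Big[1+\frac c{i\varpi}\Big(\frac{2b-2}\varkappa-\frac1{\varkappa^2}\Big)\Big],\\
\tau_1(b,\varpi)&=\frac{\Lambda^{b-1}}\varkappa\Big[1+\frac c{i\varpi}\Big(2-2b+\frac{2b-4}\varkappa-\frac1{\varkappa^2}\Big)\Big].
\end{align*}
In \eqref{eq:contr} we may replace $\tau_j(b,\varpi)$ by $\tau_j(b,\omega)$, with an error $O(\omega^{-2})$. The contribution then becomes $\ell_\gamma^\sharp\varphi(\ell_\gamma)e^{-i\omega\ell_\gamma}\tau_j(b,\omega)$.

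We combine this with \eqref{eq:ord}, Proposition \ref{pp:spec} and \eqref{eq:red}. For $i=0$ only $k=0$ contributes, with the coefficient $\tau_0(\frac12,\omega)$. This is \eqref{eq:first}. For $i=1$ the coefficient is $\tau_0(\frac12,\omega)+\tau_1(\frac12,\omega)-\tau_0(-\frac12,\omega)$. So the second band has the coefficient
\[
\tau_1(\tfrac12,\omega)-\tau_0(-\tfrac12,\omega)=\frac c{i\omega}\cdot\frac1{\Lambda^{1/2}(\Lambda-1)}+O(\omega^{-2}).
\]
This is \eqref{eq:second}. The total error is $O(h^2R^{-1}+h^4R^C)$, which is $O(\omega^{-1-\epsilon/2})$ for small $\epsilon$. \qed

\subsection{Zeros and poles are almost equally numerous}
Formula \eqref{eq:second} produces singularities, but does not tell zeros from poles. For this we use the operator $J$. Let $\Omega=\omega^{2/3}$ and $\varphi(t)=\pi^{-1/2}\Omega e^{-\Omega^2t^2}\theta_0(t)$. In vertical strips we then have $g(s)=e^{(s-i\omega)^2/4\Omega^2}$, up to a rapidly decreasing error of size $O(h^\infty)$.

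\begin{Lemma}\label{lm:count}
If the flow is pinched, then $\sum_{\rho\in\cS}\ord(\rho)g(\rho)=O(\omega^{1/2})$ for this $g$.
\end{Lemma}

\begin{proof}
We indicate the indices $k,i$ by subscripts. Put $Y_+=Y^\sharp_{0,1}-Y^\sharp_{0,0}$ and $Y_-=Y^\sharp_{1,1}$. By Proposition \ref{pp:spec} the sum is $\Tr(Y_+Z_g)-\Tr(Y_-Z_g)$, up to a negligible error. The idempotent $(1-\Pi_{0,1})\Pi_{0,0}$ is $\cO(h^2R^C)$, hence $\equiv0$. It follows that $Y_\pm ZY_\pm\equiv Y_\pm$.

For bounded $t$ put $\mathbf U_\pm(t)=Y_\pm Z_{t_0+t}$. By \eqref{eq:semi}, $\mathbf U_\pm(t)\mathbf U_\pm(t')\equiv\mathbf U_\pm(t+t')$. By \eqref{eq:prod} and \eqref{eq:sharp}, $\mathbf U_+(t)$ and $\mathbf U_-(t)$ equal $[\sT_1]_t$ and $[\sT_0]_t$ up to $\cO(h^2R^C)$. Hence
\[
\mathbf U_-(-t)[J]_0\mathbf U_+(t)=[J]_0+\cO(h^2R^C).
\]
Let $\mathbf J$ be the average of the left-hand side against a fixed test function of $t$ with integral one. Translating the test function, we get
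\[
\mathbf U_-(-t)\,\mathbf J\,\mathbf U_+(t)-\mathbf J=\cO(|t|h^2R^C+h^N).
\]
Since $JJ'=\sT_0$ and $J'J=\sT_1$, a Neumann series turns $\mathbf U_+(0)[J']_0\mathbf U_-(0)$ into an operator $\mathbf J'=\cO(R^C)$ with $\mathbf J\mathbf J'\equiv\mathbf U_-(0)$ and $\mathbf J'\mathbf J\equiv\mathbf U_+(0)$. Thus $\mathbf J\mathbf U_+(t)\mathbf J'-\mathbf U_-(t)=\cO(|t|h^2R^C+h^N)$. Integrating against $\varphi(t)e^{-i\omega t}$ gives
\[
\Delta:=\mathbf JY_+Z_g\mathbf J'-Y_-Z_g=\cO(\Omega^{-1}h^2R^C).
\]
The sum in the lemma is $\Tr\Delta$, up to a negligible error. Finally $\Delta\equiv Y_-Z\Delta$, and $\|Z\|_{\mathrm{tr}}\le h^{-4}R^C$ by the Hilbert-Schmidt norm of $\chi$. So $\Tr\Delta=O(\omega^{1/3}R^C)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:poles}}
Choose $\ell$ with $a(\ell)\ne0$, and a test function which equals $1$ at $\ell$ and vanishes at all other periods. The right-hand side of \eqref{eq:second} then has modulus comparable to $\omega^{-1}$. Let $0<\delta'<1/6$. On the left-hand side, the terms with $|\Im\rho-\omega|>\omega^{\delta'}$ contribute $O(\omega^{-\infty})$, since the number of singularities grows polynomially. So for every large $\omega$ there is a zero or a pole in $\cS$ with $|\Im\rho-\omega|\le\omega^{\delta'}$.

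Now take the function $g$ of Lemma \ref{lm:count}. For $\rho\in\cS$ with $|\Im\rho-\omega|\le\omega^{3/4}$ we have
\[
\Re g(\rho)=(1+o(1))\,e^{-(\Im\rho-\omega)^2/4\Omega^2}+O(h^\infty),
\]
and the other singularities contribute $O(h^\infty)$. Let $n_+(\omega)$ and $n_-(\omega)$ be the sums of $|\ord(\rho)|\Re g(\rho)$ over the zeros and over the poles in $\cS$. The previous paragraph gives $n_++n_-\ge C^{-1}\omega^{2/3-\delta'}$, and Lemma \ref{lm:count} gives $n_+-n_-=O(\omega^{1/2})$. Hence both $n_+$ and $n_-$ are at least a constant times $\omega^{2/3-\delta'}$.

Integrate over $\omega\in[T/4,T/2]$. Each singularity with $0<\Im\rho<T$ contributes $O(T^{2/3})$ times its multiplicity, and the others are negligible. So this region contains at least a constant times $T^{1-\delta'}$ zeros, and at least as many poles up to a constant factor. Taking $\delta'<\delta$ completes the proof. \qed

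\end{document}
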